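\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
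\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Heegner Points and Ihara's Lemma]{Heegner Points and Ihara's Lemma for Unitary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ihara's lemma for the mod $\ell$ \'etale cohomology of the compact Shimura varieties attached to hermitian spaces of signature $(n-1,1)$, for every $n$. Let $\ell>n$ be a prime of good reduction, and localize the cohomology at a non-Eisenstein, decomposed generic maximal ideal. We show that all its irreducible submodules at a split place $v\nmid\ell$ are generic. Nothing is assumed about the norm of $v$ modulo $\ell$, the level at $v$, or the Galois representation at $v$. The proof expands mod $\ell$ automorphic forms around Heegner points and twists the leading terms by anticyclotomic characters of growing conductor. It shows, in any signature, that a form which is generic at one split place is generic at all of them. We deduce the injectivity of the degeneracy maps and a level raising theorem.
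\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The work of Cornut \cite{Co} and Vatsal \cite{Va1,Va2} on the non-triviality of Heegner points combines two facts about modular curves. One is the equidistribution of the reductions of Heegner points. It now holds when both the discriminant and the conductor vary, by Jetchev and Kane \cite{JK}, and also for pairs of Galois conjugates, by Kim \cite{Kim}. The other is Ihara's lemma \cite{Ih}, which converts this information into information about mod $\ell$ cohomology. Ihara's lemma also underlies level raising, and its absence is a basic obstacle to such arguments on Shimura varieties of higher dimension.

Clozel, Harris and Taylor \cite{CHT}, working with definite unitary groups, found the form that the lemma should take in rank $n$. After localization at a non-Eisenstein ideal, every irreducible $\GL_n$-submodule should have a Whittaker model. The same statement is expected for the middle cohomology of unitary Shimura varieties (see \cite{Bo}). In rank two, Ihara's lemma was proved for Shimura curves by Diamond and Taylor \cite{DT} and by Manning and Shotton \cite{MSh}, and for Hilbert modular varieties by Dimitrov \cite{Di}. For $n\geq3$, the closest earlier results are those of Thorne \cite{Th}, Boyer \cite{Bo} and Yang \cite{Ya}. They impose conditions at the place in question, on its norm modulo $\ell$ or on the local Galois representation.

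Here we prove the statement at all split places for the compact ball quotients that come from hermitian spaces. We run the argument of Cornut and Vatsal in the opposite direction: Heegner points and anticyclotomic twists are the input, and Ihara's lemma is the conclusion.

\subsection{Notation and hypotheses}

Let $F$ be a CM field with maximal totally real subfield $F^+$, and let $\A$ be the ring of finite ad\`eles of $F^+$. Let $V$ be a hermitian space over $F$ of dimension $n\geq2$, with signature $(r_\tau,s_\tau)$ at the real place $\tau$ of $F^+$. We assume that $V$ is definite at some real place and that
$$
d:=\sum_\tau r_\tau s_\tau\geq1 .
$$
Put $G=\U(V)$. For a neat compact open subgroup $K=\prod K_v$ of $G(\A)$, let $X_K$ be the associated Shimura variety. It is smooth and projective of dimension $d$ over its reflex field $E$. We speak of the \emph{ball case} if the signature is $(n-1,1)$ at one place and $(n,0)$ at the others. Then $d=n-1$ and $E=F$.

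Fix an odd prime $\ell$ unramified in $F$, put $k=\overline{\F}_\ell$, and fix an embedding $\Qbar\hookrightarrow\Qbar_\ell$. It determines a place $\lambda$ of $E$. We always assume that $K_\ell$ is the stabilizer of a self-dual lattice in $V\otimes\Q_\ell$. Then $X_K$ has a smooth projective canonical model over $\cO_{E,\lambda}$ (see \cite{Ki,RSZ}), and we write $Y_K$ for its fibre over $k$. As the level prime to $\ell$ varies, these models form a tower with finite \'etale transition maps and a right action of $G(\A^\ell)$.

A \emph{split place} is a finite place $v\nmid\ell$ of $F^+$ that splits in $F$. We choose a place of $F$ above it, so that $G_v:=G(F_v^+)\cong\GL_n(F^+_v)$, and we write $q_v$ for its norm.

\subsection{Generic representations and generic ideals}\label{subsec:generic}

A smooth $k$-representation of $G_v$ is \emph{generic} if it has a non-zero Whittaker functional, and \emph{degenerate} otherwise. The functor of Whittaker coinvariants is exact, so sums and subquotients of degenerate representations are degenerate.

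Fix a split place $v$. Let $S$ be a finite set of rational primes containing $\ell$, the prime below $v$, and the primes at which $F$ is ramified or $K$ is not hyperspecial. Let $\T$ be the $\Z$-algebra generated by the spherical Hecke operators at the split places outside $S$. A maximal ideal $\m\subset\T$ with finite residue field of characteristic $\ell$ has Satake parameters $\alpha_{w,1},\dots,\alpha_{w,n}\in k^\times$ at each such place $w$. We use the following standard terms.
\begin{itemize}
\item $\m$ is \emph{non-Eisenstein} if these parameters are the Frobenius eigenvalues of an irreducible representation $\bar\rho_\m:\Gal(\overline F/F)\to\GL_n(k)$.
\item $\m$ is \emph{generic at $w$} if $\alpha_{w,i}\neq q_w\alpha_{w,j}$ for all $i\neq j$.
\item $\m$ is \emph{decomposed generic} if it is generic at all places above some prime $p\notin S$ that splits completely in $F$.
\end{itemize}
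Our object of study is the admissible representation of $G_v$
$$
\cH_\m:=\varinjlim_{U_v}H^d_{\text{\'et}}\bigl(X_{K^vU_v,\Qbar},\F_\ell\bigr)_\m .
$$
It carries commuting actions of $\T$ and $\Gal(\overline E/E)$. From now on, the cohomology of $X_K$ means its geometric \'etale cohomology.

\subsection{Main results}\label{subsec:main}

\noindent\emph{1. Ihara's lemma for ball quotients.}

\begin{thm}\label{thm:main1}
Assume that we are in the ball case, that $\ell>n$, and that $\m$ is non-Eisenstein and decomposed generic. Then every irreducible $G_v$-submodule of $\cH_\m\otimes k$ is generic.
\end{thm}

\begin{rem}
The split place $v$ is arbitrary. In particular we allow $q_v\equiv1\pmod\ell$, which is the case used in \cite{CHT}, and we allow $\bar\rho_\m$ to be trivial or wildly ramified at $v$.
\end{rem}

\begin{rem}
Our method does not reach inert places $v$, level divisible by $\ell$, or unitary groups attached to division algebras.
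\end{rem}

\noindent\emph{2. A local-global principle for mod $\ell$ forms.}
The main step concerns coherent cohomology. It holds in every signature and involves no Galois representations.

\begin{thm}\label{thm:main2}
Let $\cE$ be a $G(\A^\ell)$-equivariant vector bundle on the tower $(Y_K)$, and let $f\in H^0(Y_K,\cE)$. If $f$ generates a generic representation of $G_w$ at one split place $w$, then it generates a generic representation of $G_v$ at every split place $v$.
\end{thm}

\begin{rem}
The proof borrows from several sources. Anticyclotomic twists of large conductor are used as in \cite{Co,Va2}. Forms of all weights are controlled through their leading terms on a finite Hecke-stable set, an idea of Serre \cite{Se}. Testing an automorphic representation by restriction to a subgroup recalls Burger and Sarnak \cite{BS}. The passage from Theorem~\ref{thm:main2} to \'etale cohomology follows Diamond and Taylor \cite{DT}.
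\end{rem}

\noindent\emph{3. Ihara's lemma in other signatures.}

\begin{thm}\label{thm:main3}
Let the signature be arbitrary, let $\ell\geq d+2$, and let $\m$ be generic at some split place outside $S$. Assume that $H^0(Y_K,\Omega^d)_\m\neq0$ and that the irreducible Galois subquotients of $\cH_\m$ are all isomorphic. Then every irreducible $G_v$-submodule of $\cH_\m\otimes k$ is generic.
\end{thm}

\noindent\emph{4. Degeneracy maps and level raising.}
Suppose that $K_v$ is hyperspecial, and let $I_v\subset K_v$ be an Iwahori subgroup. The module $k[I_v\backslash G_v/K_v]$ is free of rank $n!$ over the spherical Hecke algebra. A basis gives $n!$ degeneracy maps from level $K$ to level $K^vI_v$.

\begin{cor}\label{cor:degeneracy}
Under the hypotheses of Theorem~\ref{thm:main1}, the sum of the degeneracy maps
$$
H^d(X_K,k)_\m^{\oplus n!}\longrightarrow H^d(X_{K^vI_v},k)_\m
$$
is injective.
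\end{cor}

\begin{cor}\label{cor:raising}
Suppose in addition that $H^d(X_K,k)_\m$ contains an eigenvector for the spherical Hecke algebra at $v$ whose Satake parameters satisfy $\alpha_i=q_v\alpha_j$ for some $i\neq j$. Then an automorphic representation of $G$ that is ramified at $v$ contributes to $H^d(X_{K^vU_v},\Z_\ell)_\m\otimes\Qbar_\ell$ for some $U_v$.
\end{cor}

\section{Heegner points and supersingular points}\label{sec:points}

Given a decomposition $V=W\perp L$ with $\dim L=1$, put $H=\U(W)\subset G$. At a split place, a suitable basis identifies $H_v\subset G_v$ with the upper left block $\GL_{n-1}\subset\GL_n$. In this section we find a point of the special fibre whose Hecke orbit under $H$ is finite at each level and meets every connected component.

\subsection{A point with a large stabilizer}

\begin{lem}\label{lem:point}
There exist
\begin{itemize}
\item a decomposition $V=W\perp L$;
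\item an inner form $I$ of $H$ over $F^+$ that is compact at infinity and is identified with $H$ over $\A^\ell$ by an inner twisting;
\item a compact open subgroup $J_\ell\subset I(F^+\otimes\Q_\ell)$;
\item a point $y\in\varprojlim_{K^\ell}Y_K(k)$
\end{itemize}
such that the image of $I(F^+)\cap J_\ell$ in $H(\A^\ell)$ fixes $y$.
\end{lem}

\begin{proof}
\emph{1. Heegner points.} Suppose that $\min(r_\tau,s_\tau)\leq1$ for all $\tau$. This includes the ball case. By weak approximation we can choose $L$ so that $W$ is definite at every real place. Then $H(F^+\otimes\R)$ is compact. It fixes the point $z_0$ of the symmetric domain determined by the decomposition $W\perp L$.

The point $x=[z_0,1]$ is special, so it is defined over $\Qbar$ at each level. For $n=2$ it is a Heegner point on a Shimura curve. Take $I=H$ and $J_\ell=H(F^+\otimes\Q_\ell)\cap K_\ell$. For $\gamma\in H(F^+)\cap J_\ell$ we have
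$$
x\gamma^\ell=[z_0,\gamma^\ell]=[\gamma^{-1}z_0,\gamma_\ell^{-1}]=x .
$$
The integral models are proper, so $x$ has a reduction $y$, and reduction commutes with $G(\A^\ell)$.

\emph{2. Supersingular points.} In the remaining signatures, which are not needed for Theorem~\ref{thm:main1}, let $L$ be spanned by a vector of the self-dual lattice whose norm is a unit at $\ell$. Then $K_\ell$ meets $H\times\U(L)$ in a hyperspecial subgroup. By the extension property, the canonical model of the Shimura variety of $H\times\U(L)$ maps equivariantly to that of $G$.

The basic locus of the smaller variety is non-empty \cite{KMS}. By Rapoport--Zink uniformization (\cite[Ch.~6]{RZ}, and \cite{She} for abelian type), it receives an equivariant map from a set
$$
\tilde I(F^+)\backslash\bigl(\mathcal M\times(H\times\U(L))(\A^\ell)\bigr).
$$
Here $\tilde I=I\times\U(L)$ with $I$ as in the statement, and $\mathcal M$ is a non-empty set on which $\tilde I(F^+\otimes\Q_\ell)$ acts with open stabilizers. Choose $\mu\in\mathcal M$, let $y$ be the image of $(\mu,1)$, and let $J_\ell$ be a compact open subgroup fixing $\mu$.
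\end{proof}

\subsection{Connected components}

Let $v\neq w$ be split places and put $H_{vw}=H_v\times H_w$. Fix $K^{vw}$, and let $Y$ be the inverse limit of the $Y_U$ over the groups $U=K^{vw}U_vU_w\subset K$. Let $\Delta$ be the group of elements of $F^\times$ of relative norm one that are units away from $v$ and $w$. We view $\Delta$ inside $(F_v^+)^\times\times(F_w^+)^\times$.

\begin{prop}\label{prop:points}
There are points $y_1,\dots,y_t\in Y(k)$ and cocompact lattices $\Gamma_1,\dots,\Gamma_t\subset H_{vw}$ such that:
\begin{enumerate}
\item $\Gamma_j$ fixes $y_j$, and $\det\Gamma_j\subset\Delta$;
\item for every $U$, each connected component of $Y_U$ contains the image of $y_jh$ for some $j$ and some $h\in H_{vw}$.
\end{enumerate}
\end{prop}

\begin{proof}
The models are smooth and proper, so $Y_U$ and $X_U$ have the same geometric components. Strong approximation for $\SU(V)$ identifies the set of these with
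$$
\U(1)(F^+)\backslash\U(1)(\A)/\det U,
$$
and Hecke translations act through the determinant. The map $\det:H(\A)\to\U(1)(\A)$ is onto, and $\U(1)$ satisfies weak approximation. So we may choose $h_1,\dots,h_t\in H(\A^{\ell vw})$ whose determinants represent the finite group
$$
\U(1)(F^+)\backslash\U(1)(\A)/\det(K^{vw}H_{vw}).
$$
The images $y_j\in Y(k)$ of the points $yh_j$ then satisfy (2).

Let $\Gamma_j$ be the group of $\gamma\in I(F^+)$ with $\gamma_\ell\in J_\ell$ and $\gamma^{\ell vw}\in h_jK^{\ell vw}h_j^{-1}$. As $I$ is compact at infinity, $\Gamma_j$ is a cocompact lattice in $H_{vw}$. Its elements lie in compact groups away from $v$ and $w$, so $\det\Gamma_j\subset\Delta$. For $\gamma\in\Gamma_j$, Lemma~\ref{lem:point} gives
$$
yh_j\gamma_{vw}=y\gamma^\ell(\gamma^{\ell vw})^{-1}h_j\in yh_jK^{\ell vw}.
$$
This proves (1).
\end{proof}

\section{Modular representations of $\GL_n$ and their derivatives}\label{sec:local}

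Let $\mathsf F$ be a finite extension of $\Q_p$, with $p\neq\ell$. Let $\cO$ be its ring of integers, $\varpi$ a uniformizer, and $q$ the size of its residue field. Write $G_m=\GL_m(\mathsf F)$ and let $N_m$ be the upper unipotent subgroup. Let $\psi$ be the non-degenerate character of $N_m$ defined by an additive character with conductor $\cO$. Put $\cW_m=\ind_{N_m}^{G_m}\psi$ (compact induction). All representations are smooth and over $k$.

\subsection{Results from the literature}\label{subsec:facts}
We use the following four facts.

\smallskip
\noindent\emph{1. Depth} \cite[II.5]{Vi}. Every representation of $G_m$ is the direct sum of its components of given depth, and unramified twists preserve depth. For each $r$ there is an open pro-$p$ subgroup that fixes a non-zero vector in every irreducible representation of depth at most $r$. Hence an admissible representation of bounded depth has finite length. This applies in particular to a finitely generated admissible representation. Jacquet functors preserve finite length.

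\smallskip
\noindent\emph{2. The Bernstein--Zelevinsky filtration} \cite{BZ}, \cite[III.1]{Vi}. A representation $A$ of $G_n$ has derivatives $A^{(i)}$, for $1\leq i\leq n$. These are representations of $G_{n-i}$, of finite length if $A$ is, and $A^{(n)}$ is the space of Whittaker coinvariants. The restriction of $A$ to $G_{n-1}$ has a filtration with graded pieces
\begin{equation}\label{eqn:BZ}
\Ind_{P_i}^{G_{n-1}}(A_i\otimes\cW_{i-1}),\qquad 1\leq i\leq n .
\end{equation}
Here $P_i$ is the standard parabolic subgroup with Levi factor $G_{n-i}\times G_{i-1}$, and $A_i$ is an unramified twist of $A^{(i)}$. The piece with $i=n$ is $A^{(n)}\otimes\cW_{n-1}$, and it is a subrepresentation.

\smallskip
\noindent\emph{3. Principal series} \cite{MS}. The unramified principal series with Satake parameters $\alpha_1,\dots,\alpha_n$ has exactly one generic constituent, counted with multiplicity. It is irreducible if and only if $\alpha_i\neq q\alpha_j$ for all $i\neq j$.

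\smallskip
\noindent\emph{4. The universal unramified module} \cite{Mo}. Let $\cU=k[G_n/\GL_n(\cO)]$ and let $Z$ be the spherical Hecke algebra. Then $\cU$ is flat over $Z$. For a character $\theta:Z\to k$, the representation $\cU_\theta=\cU\otimes_{Z,\theta}k$ embeds in $\Ind_{N_n}^{G_n}\psi$. It has the same semisimplification as the principal series attached to $\theta$.

\smallskip
By the last two facts, the socle of $\cU_\theta$ is irreducible and generic, and the quotient by the socle is degenerate.

\subsection{Restriction to $\GL_{n-1}$}
Generic and degenerate representations behave in opposite ways when their restrictions are twisted.

\begin{lem}\label{lem:generic}
Let $A$ be a generic representation of $G_n$ and let $\eta:\cO^\times\to k^\times$ be a smooth character. Then $A$ contains a non-zero vector on which $\GL_{n-1}(\cO)$ acts by $\eta\circ\det$.
\end{lem}

\begin{proof}
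By \eqref{eqn:BZ}, $A$ contains $\cW_{n-1}$. Take the function supported on $N_{n-1}\GL_{n-1}(\cO)$ given by $ug\mapsto\psi(u)\eta(\det g)$. It is well defined because both characters are trivial on $N_{n-1}\cap\GL_{n-1}(\cO)$.
\end{proof}

The next argument is the one behind the local functional equation in \cite{JPSS}.

\begin{lem}\label{lem:degenerate}
Let $A$ be a degenerate representation of $G_n$ of finite length, and let $\sigma$ be an irreducible representation of $G_{n-1}$. There are only finitely many unramified characters $\xi$ of $\mathsf F^\times$ with
$$
\Hom_{G_{n-1}}(A,\sigma\otimes(\xi\circ\det))\neq0 .
$$
\end{lem}

\begin{proof}
Since $A^{(n)}=0$, we can refine \eqref{eqn:BZ} to a finite filtration whose pieces are $\Ind_{P_i}^{G_{n-1}}(\pi\otimes\cW_{i-1})$, with $\pi$ irreducible and $i\leq n-1$. A non-zero map from $A$ to $\sigma\otimes(\xi\circ\det)$ induces a non-zero map from one of these pieces.

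Take contragredients and apply Frobenius reciprocity. We obtain a non-zero map of representations of $G_{n-i}\times G_{i-1}$,
$$
R\otimes(\xi\circ\det)^{-1}\longrightarrow\delta\otimes(\pi\otimes\cW_{i-1})^\vee ,
$$
where $R$ is the Jacquet module of $\sigma^\vee$ along $P_i$ and $\delta$ is a modulus character. The element $\diag(\varpi 1_{n-i},1_{i-1})$ acts on the target by a scalar independent of $\xi$, since $\pi$ has a central character. It has finitely many generalized eigenvalues on $R$, which has finite length. So $\xi(\varpi)^{n-i}$ lies in a finite set. As $n-i\geq1$, so does $\xi(\varpi)$.
\end{proof}

\section{Anticyclotomic twists and Taylor expansions}\label{sec:proof}

We now prove Theorem~\ref{thm:main2}. Genericity at $w$ supplies forms that transform by any given anticyclotomic character. After untwisting, their leading terms along the orbits of Section~\ref{sec:points} lie in a space that does not depend on the character. Lemma~\ref{lem:degenerate} shows that this cannot happen for a form that is degenerate at $v$.

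We keep the notation of Proposition~\ref{prop:points}.

\subsection{Characters of large conductor}

\begin{lem}\label{lem:chars}
There are smooth characters $\chi=\chi_v\chi_w$ of $(F_v^+)^\times\times(F_w^+)^\times$ with values in $k^\times$, trivial on $\Delta$, for which $\chi_v$ is unramified and of arbitrarily large order.
\end{lem}

\begin{proof}
Let $C$ be the quotient of $(F_v^+)^\times\times(F_w^+)^\times$ by $\Delta\,\cO_v^\times$. An element of $\Delta$ that is a unit at $v$ and $w$ is a root of unity, by Kronecker's theorem. So $\cO_w^\times/\mu(F)$ is a subgroup of $C$.

Let $\beta$ generate a positive power of the chosen prime of $F$ above $v$. Then $\delta=\beta/\bar\beta\in\Delta$ has valuation $e>0$ at $v$, and at $w$ it is a unit of infinite order. The group $\cO_w^\times/\mu(F)$ is the product of a finite group and a pro-$p$ group, with $p\neq\ell$. It therefore has smooth characters $\eta$ with values in $k^\times$ for which $\eta(\delta_w)$ has arbitrarily large order.

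Since $k^\times$ is divisible, $\eta$ extends to a character $\chi$ of $C$. It satisfies $\chi_v(\varpi_v)^e=\eta(\delta_w)^{-1}$.
\end{proof}

\subsection{Leading terms}
Put $M=\varinjlim_UH^0(Y_U,\cE)$, a smooth representation of $G_v\times G_w$. The transition maps are \'etale, so the completed local ring of $Y_U$ at the image of $y_j$ does not depend on $U$. Thus each element of $M$ has a well-defined order of vanishing at $y_j$.

The group $\Gamma_j$ acts $k$-linearly on the cotangent space $T_j^*$ at $y_j$ and on the fibre $\cE(y_j)$. It is finitely generated, being a cocompact lattice in a compactly generated group. Every finitely generated linear group over $k=\overline\F_\ell$ is finite. Hence the kernel $\Gamma_j'$ of the action on $T_j^*\oplus\cE(y_j)$ has finite index in $\Gamma_j$, and is again a cocompact lattice in $H_{vw}$. The point is that this one lattice acts trivially on
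$$
\Sym^m(T_j^*)\otimes\cE(y_j)\qquad\text{for every }m\geq0 .
$$

\begin{lem}\label{lem:leading}
Let $B\subset M$ be a non-zero subspace stable under $H_{vw}$. For some $j$ there is a non-zero $\Gamma_j'$-invariant linear form $\Lambda:B\to k$.
\end{lem}

\begin{proof}
A non-zero $b\in B$ is non-zero on some connected component of some $Y_U$. That component is smooth and connected, so $b$ has a non-zero germ at each of its points. By Proposition~\ref{prop:points}(2), some translate $hb\in B$ has a non-zero germ at some $y_j$.

Let $m$ be the least order of vanishing at $y_j$ of an element of $B$. The term of degree $m$ of the Taylor expansion is a non-zero $\Gamma_j$-equivariant map $B\to\Sym^m(T_j^*)\otimes\cE(y_j)$. Compose it with a linear form that does not vanish on its image.
\end{proof}

Define
$$
\cS_j:=C^\infty\bigl(\Gamma_j'\backslash H_{vw}/\GL_{n-1}(\cO_w),\,k\bigr).
$$
This is an admissible representation of $H_v$, because $\Gamma_j'$ is cocompact.

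\subsection{Proof of the local-global principle}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
We may assume that $v\neq w$. Let $A\subset M$ be the $G_v$-representation generated by $f$, and suppose that it is degenerate. It is admissible, since the varieties $Y_U$ are projective, so it has finite length.

Decompose $A|_{H_v}$ by depth. Choose $r$ so that $f$ lies in the direct summand $A_0$ of depth at most $r$. Let $\Sigma$ be the set of irreducible subquotients of $\cS_1,\dots,\cS_t$ of depth at most $r$. It is a finite set.

Let $\chi$ be a character as in Lemma~\ref{lem:chars}. Apply Lemma~\ref{lem:generic} to the $G_w$-representation generated by $f$. We obtain an element $u_\chi$ of the group algebra $k[G_w]$ such that $u_\chi f\neq0$ and $\GL_{n-1}(\cO_w)$ acts on $u_\chi f$ by $\chi_w\circ\det$. Since $G_v$ commutes with $G_w$, the group $\GL_{n-1}(\cO_w)$ acts by the same character on all of $u_\chi A$.

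Let $B$ be the span of the $H_w$-translates of $u_\chi A_0$. It is stable under $H_{vw}$ and contains $u_\chi f$. Take $j$ and $\Lambda$ as in Lemma~\ref{lem:leading}. For $a\in A_0$, define
$$
\Phi_a(h):=\chi(\det h)^{-1}\Lambda(hu_\chi a),\qquad h\in H_{vw}.
$$
This function is left invariant under $\Gamma_j'$, because $\chi$ is trivial on $\det\Gamma_j'\subset\Delta$. It is right invariant under $\GL_{n-1}(\cO_w)$ by the choice of $u_\chi$. So $\Phi_a\in\cS_j$. For $h'\in H_v$ we have
$$
\Phi_{h'a}(h)=\chi_v(\det h')\,\Phi_a(hh').
$$
As $\Lambda\neq0$, the rule $a\mapsto\Phi_a$ is a non-zero $H_v$-equivariant map
$$
A_0\longrightarrow\cS_j\otimes(\chi_v\circ\det).
$$

The image is admissible and has depth at most $r$, so it has finite length. Since $\chi_v$ is unramified, the image has a quotient $\sigma\otimes(\chi_v\circ\det)$ with $\sigma\in\Sigma$. Since $A_0$ is a direct summand of $A|_{H_v}$, we conclude that
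$$
\Hom_{H_v}\bigl(A,\sigma\otimes(\chi_v\circ\det)\bigr)\neq0\quad\text{for some }\sigma\in\Sigma .
$$
Neither $A$ nor $\Sigma$ depends on $\chi$. By Lemma~\ref{lem:degenerate}, there are only finitely many possibilities for $\chi_v$. This contradicts Lemma~\ref{lem:chars}.
\end{proof}

\section{Passage to \'etale cohomology}\label{sec:etale}

In this section $\ell\geq d+2$.

\subsection{The comparison theorem}
We use the theory of Fontaine and Laffaille \cite{FL}, together with the comparison theorem of Fontaine--Messing \cite{FM} and Faltings \cite{Fa}. The field $E_\lambda$ is unramified over $\Q_\ell$, the varieties have good reduction at $\lambda$, and $d\leq\ell-2$. So there is an exact functor $\D$ to filtered vector spaces over the residue field of $\lambda$, with the following properties.
\begin{itemize}
\item It is defined on a category of $\F_\ell[\Gal(\overline E_\lambda/E_\lambda)]$-modules that is closed under sums and subquotients and contains each $H^d(X_U,\F_\ell)$.
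\item It sends $H^d(X_U,\F_\ell)$ to the de Rham cohomology of the special fibre with its Hodge filtration, compatibly with pull-backs and Hecke operators prime to $\ell$.
\item Morphisms are strict for the filtrations.
\end{itemize}
Thus $\mathrm F(N):=\Fil^d\D(N)\otimes k$, with the tensor product taken over the residue field, is an exact functor, and
\begin{equation}\label{eqn:top}
\mathrm F\bigl(H^d(X_U,\F_\ell)\bigr)=H^0(Y_U,\Omega^d).
\end{equation}
Normalize Hodge--Tate weights so that those of $H^d(X_U,\Q_\ell)$ lie in $[0,d]$. If $T$ is a stable lattice in a crystalline representation whose weights lie in $[0,d]$ and include $d$, then $\mathrm F(T/\ell T)\neq0$.

\subsection{The degenerate part of the cohomology}
The sum of all degenerate $G_v$-submodules of $\cH_\m\otimes k$ is degenerate. It is stable under $\Gal(k/\F_\ell)$, because all non-degenerate characters of $N_n$ are conjugate under the diagonal torus. So it has the form $\cN\otimes k$ for a subspace $\cN\subset\cH_\m$. This subspace is stable under $G_v$, $\T$ and $\Gal(\overline E/E)$. Theorems~\ref{thm:main1} and~\ref{thm:main3} say that $\cN=0$.

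Let $p$ be the residue characteristic of $v$, and let $U_v$ run over the open pro-$p$ subgroups of $K_v$. For $U=K^vU_v$ we have $\cH_\m^{U_v}=H^d(X_U,\F_\ell)_\m$.

\begin{prop}\label{prop:weight}
If $\m$ is generic at some split place $w$ outside $S$, then $\mathrm F(\cN^{U_v})=0$ for all $U_v$.
\end{prop}

\begin{proof}
By \eqref{eqn:top}, $P:=\varinjlim\mathrm F(\cN^{U_v})$ is a subspace of $\varinjlim H^0(Y_{K^vU_v},\Omega^d)_\m$ that is stable under $G_v$ and $\T$.

We first show that $P$ is degenerate. For a compact open subgroup $N_0\subset N_n$, let $e_\psi$ be the projector onto the $(N_0,\psi)$-eigenvectors. A representation is degenerate if and only if each of its vectors is killed by $e_\psi$ for all large $N_0$. Given $U_v$, choose $N_0$ so large that $e_\psi$ kills the finite-dimensional space $\cN^{U_v}\otimes k$.

Let $e$ be the sum of the distinct $\Gal(k/\F_\ell)$-conjugates of $e_\psi$. It kills $\cN^{U_v}$, and on $U_v$-fixed vectors it acts as a finite $\F_\ell$-linear combination of elements of $G_v$. By functoriality, $e$ kills $\mathrm F(\cN^{U_v})$. So does $e_\psi=e_\psi e$. Hence $P$ is degenerate.

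If $P\neq0$, it contains an eigenvector $f$ for $\T$. Its character $\theta$ at $w$ comes from an embedding $\T/\m\hookrightarrow k$, so its Satake parameters satisfy $\alpha_i\neq q_w\alpha_j$ for $i\neq j$. By Section~\ref{subsec:facts}, $\cU_\theta$ is irreducible and generic. The $G_w$-representation generated by $f$ is a non-zero quotient of $\cU_\theta$, so it is generic. By Theorem~\ref{thm:main2}, $f$ generates a generic representation of $G_v$ inside $P$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
We have $H^0(Y_U,\Omega^d)_\m\neq0$ for $U=K^vU_v$, since pull-back of sections is injective. By \eqref{eqn:top} and exactness, $\mathrm F$ is non-zero on some irreducible Galois subquotient of $\cH_\m$, hence on all of them. So $\mathrm F(\cN^{U_v})=0$ forces $\cN^{U_v}=0$.
\end{proof}

\subsection{Proof of the main theorem}
In the ball case we use two known results on the cohomology. Neither was needed above.

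\smallskip
\noindent\emph{1. Vanishing.} If $\m$ is decomposed generic, then
\begin{equation}\label{eqn:vanishing}
H^i(X_U,\F_\ell)_\m=0\qquad\text{for }i\neq d
\end{equation}
and every $U=K^vU_v\subset K$. This is the theorem of Caraiani and Scholze \cite{CS}, in the generality provided by \cite{Ko,YZ}. It follows that $H^d(X_U,\Z_\ell)_\m$ is free, with reduction $H^d(X_U,\F_\ell)_\m$.

\smallskip
\noindent\emph{2. The Galois action in characteristic zero.} Let $\m$ be non-Eisenstein. Up to a fixed normalization by duals, conjugation and Tate twists, each irreducible Galois constituent of $H^d(X_U,\Z_\ell)_\m\otimes\Qbar_\ell$ is the $n$-dimensional representation attached to an automorphic representation of $G$. This is the description of the cohomology predicted by Kottwitz. See \cite{Shi,SS}, and in general \cite{KSZ}. It is recorded in this form in \cite[\S3.2]{LTXZZ}, where the case $F^+\neq\Q$, which is ours, is credited to Kisin, Shin and Zhu. Such a constituent has irreducible reduction, since $\bar\rho_\m$ is irreducible, and it has $n$ distinct Hodge--Tate weights \cite{CH}.

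\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Here $d=n-1$, so $\ell\geq d+2$. Suppose that $N:=\cN^{U_v}$ is non-zero. By the two results above and the Brauer--Nesbitt theorem, there is a finite field $\kappa$ such that $N\otimes\kappa$ has a Galois subquotient $\bar\rho$ which is the reduction of a constituent $\rho$ of $H^d(X_U,\Qbar_\ell)$ with $n$ distinct Hodge--Tate weights.

The representation $\rho$ is crystalline at $\lambda$ and its weights lie in $[0,n-1]$, so $d$ is one of them. If $T\subset\rho$ is a stable lattice over a large enough coefficient field, then $T/\ell T$ is a successive extension of copies of $\bar\rho$. Hence $\mathrm F(\bar\rho)\neq0$. As a Galois module over $\F_\ell$, the space $N\otimes\kappa$ is a sum of copies of $N$. So $\mathrm F(N)\neq0$, contrary to Proposition~\ref{prop:weight}.
\end{proof}

\section{Degeneracy maps and level raising}\label{sec:applications}

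We keep the hypotheses of Theorem~\ref{thm:main1} and assume that $K_v$ is hyperspecial. Put $H_K=H^d(X_K,k)_\m$. By \eqref{eqn:vanishing} and the Hochschild--Serre spectral sequence, $H_K$ injects into $\cH_\m\otimes k$. Let $\cU$ and $Z$ be as in Section~\ref{subsec:facts}, for the group $G_v$.

\begin{prop}\label{prop:universal}
The natural map $\cU\otimes_ZH_K\to\cH_\m\otimes k$ is injective.
\end{prop}

\begin{proof}
The algebra $Z$ acts on the source through a finite-dimensional quotient. So a non-zero kernel would meet the $\theta$-eigenspace of the source for some character $\theta$. By flatness, this eigenspace is $\cU_\theta\otimes_kH_K[\theta]$.

Every irreducible $G_v$-submodule of the eigenspace is the socle of $\cU_\theta\otimes f$ for some non-zero $f\in H_K[\theta]$. If that socle lies in the kernel, then $f$ generates a non-zero degenerate submodule of $\cH_\m\otimes k$. This contradicts Theorem~\ref{thm:main1}.
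\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degeneracy}]
The group $I_v$ and its pro-$p$ radical have the same orbits on $G_v/K_v$. Averaging over the radical shows that $\cU^{I_v}$ is a direct summand of the $Z$-module $\cU$. By Proposition~\ref{prop:universal}, the space $\cU^{I_v}\otimes_ZH_K\cong H_K^{\oplus n!}$ injects into $\cH_\m\otimes k$. This injection factors through the sum of the degeneracy maps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:raising}]
Suppose that all the automorphic representations in question are unramified at $v$. Let $\mathsf B\subset G_v$ be a Borel subgroup and let $U_v$ be pro-$p$. An irreducible unramified representation has at most $\#(\mathsf B\backslash G_v/U_v)$ independent $U_v$-fixed vectors. The cohomology in characteristic zero is a semisimple $G_v$-module, and the integral cohomology at $\m$ is free. Therefore
$$
\dim\cH_\m^{U_v}\leq\#(\mathsf B\backslash G_v/U_v)\cdot\dim H_K=\dim(\cU\otimes_ZH_K)^{U_v},
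$$
where the equality follows from Section~\ref{subsec:facts}. So the map of Proposition~\ref{prop:universal} is bijective. In particular $\cU_\theta$ is a quotient of $\cH_\m\otimes k$, where $\theta$ is the character of the given eigenvector.

By Poincar\'e duality, the contragredient of $\cH_\m$ is $\cH_{\m^\vee}$, where $\m^\vee$ is the dual ideal. This ideal is again non-Eisenstein and decomposed generic. The contragredient of an irreducible generic representation is generic. So Theorem~\ref{thm:main1} for $\m^\vee$ shows that every irreducible quotient of $\cU_\theta$ is generic.

The only generic constituent of $\cU_\theta$ is its socle, so $\cU_\theta$ is irreducible. This is impossible when $\alpha_i=q_v\alpha_j$ for some $i\neq j$.
\end{proof}

\end{document}
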